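\documentclass[12pt, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[scale=0.8]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\| #1\|}
\newcommand{\abs}[1]{| #1 |}
\newcommand{\Real}{\mathbb R}
\newcommand{\Int}{\mathbb Z}
\newcommand{\Comp}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathrm{T}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\ocap}{\operatorname{ocap}}
\newcommand{\mdim}{\operatorname{mdim}}
\newcommand{\rc}{\operatorname{rc}}
\newcommand{\Alt}{\operatorname{Alt}}

\begin{document}

\title{On Property (C), Rokhlin towers, and the small boundary property}
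\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Small Boundary Property, Uniform Rokhlin Property, $\mathcal Z$-Absorbing C*-Algebras, Mean Dimension}
\subjclass{46L35, 37B02}

\begin{abstract}
For every free and minimal action of a countably infinite amenable group, we show that Property (C) of Elliott and Niu is equivalent to the small boundary property; no Rokhlin hypothesis is needed. We also show that the uniform Rokhlin property is automatic for free and minimal actions of a large class of amenable groups. The class contains all infinite virtually solvable groups, and those wreath products, weakly branch groups, and topological full groups of minimal Cantor systems which are amenable. For these groups the small boundary property is equivalent to zero mean dimension, and it follows from $\mathcal Z$-absorption of the crossed product.
\end{abstract}

\maketitle

\section{Introduction}

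This paper concerns the problem, studied by Elliott and Niu in \cite{EN-I} and \cite{EN-C}, of recognizing the small boundary property of a dynamical system from its crossed product.

Let a countably infinite amenable group $\Gamma$ act freely and minimally on a compact metrizable space $X$, and put $D=\mathrm C(X)$ and $A=\mathrm C(X)\rtimes\Gamma$. The algebra $A$ falls under the classification theorem when it absorbs the Jiang--Su algebra $\mathcal Z$. The dynamical counterpart is expected to be the small boundary property (SBP) of Lindenstrauss and Weiss \cite{LW}, which implies that the mean dimension is zero. As a link between the two, the following property was proposed in \cite{EN-C}.

\begin{defn}[Definition 3.1 of \cite{EN-C}]\label{defn-C}
The pair $(D,A)$ has Property (C) if the following holds. Given $\eps>0$ and positive contractions $f,g,h\in D$ with $f,g\in\overline{hDh}$ and $\mathrm d_\tau(f)<\mathrm d_\tau(g)$ for all $\tau\in\tr(A)$, one can find a contraction $u\in\overline{hAh}+\Comp1$ such that, in the uniform trace norm,
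\begin{enumerate}
\item $ufu^*$ is within $\eps$ of $\overline{gAg}$,
\item $udu^*$ and $u^*du$ are within $\eps$ of the unit ball $(D)_1$, for every $d\in(D)_1$, and
\item $uu^*$ and $u^*u$ are within $\eps$ of $1$.
\end{enumerate}
\end{defn}

The main theorem of \cite{EN-C} says that Property (C) is equivalent to the (SBP) for actions of $\Int^d$, and more generally for actions with the uniform Rokhlin property (URP). That paper leaves open whether $\mathcal Z$-absorption implies the (SBP).

For $\Gamma=\Int$, this question was answered in \cite{OAI}, where the radius of comparison $\rc(A)$ is shown to be half of the mean dimension. Elliott and Niu \cite{EN-rc} then proved that $\rc(A)\geq\frac12\mdim(X,\Gamma)$ for actions with the (URP), with equality if the action also has Cuntz comparison of open sets (COS). Hence $\mathcal Z$-absorption implies the (SBP) in the presence of the (URP). (The corollary in the introduction of \cite{EN-rc} which lists these equivalences does not repeat the hypotheses of the theorem preceding it. We read it as carrying them; the implication is stated with the (URP) in Remark 1.2 of \cite{EN-Cartan}.)

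So the (URP) is the hypothesis common to all of these results. It holds for actions with the (SBP) \cite{KS} and for their extensions, but that is of no help when the (SBP) is to be the conclusion. The groups for which it was known to hold for all free and minimal actions are, to our knowledge, $\Int^d$ (Niu, \cite{Niu-Z}, \cite{Niu-Zd}) and more generally the abelian groups (Naryshkin, Corollary E of \cite{Nar-URP}); see also the discussion in \cite{GuL}.

Our first theorem removes the hypothesis from the main theorem of \cite{EN-C}.

\begin{thm}[Theorem \ref{thm-C}]\label{intro-C}
Let $(X,\Gamma)$ be a free and minimal dynamical system, where $\Gamma$ is any countably infinite amenable group. Then $(D,A)$ has Property (C) if, and only if, $(X,\Gamma)$ has the (SBP).
\end{thm}

Our second theorem establishes the (URP) for the following groups.

\begin{defn}\label{defn-G}
Denote by $\mathcal G$ the class of countable amenable groups $\Gamma$ which satisfy at least one of these conditions:
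\begin{enumerate}
\item[(a)] $\Gamma$ has two infinite subnormal subgroups, possibly equal, which commute elementwise;
\item[(b)] $\Gamma$ has a subnormal subgroup isomorphic to the alternating full group of a minimal Cantor system (Section \ref{sec-full}).
\end{enumerate}
\end{defn}

The class $\mathcal G$ contains every countably infinite virtually solvable group. It also contains the amenable members of each of the following families: direct products of two infinite groups, wreath products, weakly branch groups, and topological full groups of minimal Cantor systems (Example \ref{examples}).

\begin{thm}[Theorem \ref{thm-G}]\label{intro-G}
If $\Gamma\in\mathcal G$, then every free and minimal action of $\Gamma$ on a compact metrizable space has the (URP). So does every free action with the marker property.
\end{thm}

Together with \cite{EN-rc}, this answers the question of \cite{EN-C} for all groups in $\mathcal G$.

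\begin{cor}[Corollaries \ref{cor-G} and \ref{cor-nil}]
Let $(X,\Gamma)$ be free and minimal, with $\Gamma\in\mathcal G$. Then Property (C), the (SBP), and zero mean dimension are equivalent, and they hold whenever $A\cong A\otimes\mathcal Z$. If $\Gamma$ is finitely generated and virtually nilpotent, then all four conditions are equivalent, and $\rc(A)=\frac12\mdim(X,\Gamma)$.
\end{cor}

The proof of Theorem \ref{intro-C} is direct, and does not pass through Properties (S) and (E) of \cite{EN-C}. If $u$ almost normalizes the whole unit ball of $D$, then the squared modulus of its conditional expectation onto $D$ is almost a projection. Property (C) allows one to place these projections wherever they are needed.

For Theorem \ref{intro-G}, the difficulty is conjugation. Minimality provides an open set $U$ which meets every orbit and is disjoint from its translates by a given finite set $F$. At a point $x$ with $xg\in U$, however, this gives information on $gFg^{-1}$ rather than on $F$, and there is no control over $g$. We therefore look for functions with supports of small measure whose translates distinguish $x$ from $xs$, for one fixed $s\in\Gamma$ and all $x$. The (URP) turns out to be equivalent to the existence of such functions for each $s\neq e$ (Theorem \ref{criterion}, valid for all amenable groups). They exist when the orbits of the centralizer of $s$ have a small cross section, and small cross sections pass down to infinite normal subgroups.

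Several ingredients have antecedents. The choice of thresholds in Lemma \ref{sampling} is in the spirit of the general position arguments of \cite{Lind} and the staggered boundaries of \cite{Nar-URP}. The stopping-time function in Lemma \ref{three} is that of Lindenstrauss \cite{Lind}. The passage from a subgroup to the elements normalizing it is modelled on arguments for cost \cite{Gab} and for almost finiteness \cite{Nar-ext}. Exact normalizers in the uniform tracial completion are treated in \cite{EN-Cartan}; Lemma \ref{almost-proj} concerns approximate ones.

We do not prove the (URP) for all amenable groups, and we do not prove the (COS) for any new group; see Remark \ref{rem-open}. Theorems \ref{intro-C} and \ref{intro-G} do not depend on the preprints \cite{OAI} and \cite{EN-rc}, which are used only for the statements on $\rc(A)$ and $\mathcal Z$-absorption in Section \ref{sec-final}.

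\section{Preliminaries and notation}

Throughout, $\Gamma$ is a countably infinite discrete amenable group acting freely, on the right, on a nonempty compact metrizable space $X$. Minimality is assumed only where it is stated.

\subsection{Invariant measures and capacity}

Let $\mathcal M$ be the set of invariant Borel probability measures. For a Borel set $E\subseteq X$, put
$$\capa(E)=\sup_{\mu\in\mathcal M}\mu(E),\qquad \ocap(E)=\inf_{W}\,\sup_{x\in X}\frac{\abs{\{\gamma\in W: x\gamma\in E\}}}{\abs W},$$
where $W$ runs over the nonempty finite subsets of $\Gamma$. Integration gives $\capa(E)\leq\ocap(E)$, and it is standard that equality holds for closed $E$ (see Section 3 of \cite{KS}).

\begin{lem}\label{thicken}
If $E$ is closed and $\capa(E)<c$, then $E$ has an open neighbourhood $U$ with $\capa(\overline U)<c$.
\end{lem}

\begin{proof}
Let $E_n$ be the closed $1/n$-neighbourhood of $E$. If the statement fails, there are $\mu_n\in\mathcal M$ with $\mu_n(E_n)>c-1/n$. A weak* cluster point $\mu$ satisfies $\mu(E_m)\geq c$ for all $m$, and so $\mu(E)\geq c$.
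\end{proof}

\subsection{The crossed product and the small boundary property}

The canonical unitaries of $A=\mathrm C(X)\rtimes\Gamma$ satisfy $(u_\gamma du_\gamma^*)(x)=d(x\gamma)$ for $d\in D=\mathrm C(X)$. Let $\mathbb E:A\to D$ be the conditional expectation. By freeness, the tracial states of $A$ are the states $\tau=\mu\circ\mathbb E$ with $\mu\in\mathcal M$. For positive $d\in D$ one then has $\mathrm d_\tau(d)=\mu(\{d>0\})$. Write $\norm a_{2,\tau}=\tau(a^*a)^{1/2}$; the uniform trace norm is $\norm a_{2,\tr(A)}=\sup_\tau\norm a_{2,\tau}$.

The system has the (SBP) if the open sets $U$ with $\capa(\partial U)=0$ form a base of the topology. This implies $\mdim(X,\Gamma)=0$ \cite{LW}. Let $\chi_\delta$ be the function on $\Real$ which is $1$ on $[-\delta,\delta]$, is $0$ outside $(-2\delta,2\delta)$, and is linear in between.

\begin{thm}[Theorem 2.9 of \cite{EN-I}]\label{SBP-criterion}
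The system $(X,\Gamma)$ has the (SBP) if, and only if, for every real $\varphi\in D$ and every $\eps>0$ there are a real $\psi\in D$ and $\delta>0$ such that $\norm{\varphi-\psi}_{2,\tr(A)}<\eps$ and $\int\chi_\delta(\psi)\,d\mu<\eps$ for all $\mu\in\mathcal M$.
\end{thm}

\subsection{Rokhlin towers and comparison}

A castle is a finite family $(B_j,\Gamma_j)$, with bases $B_j\subseteq X$ and finite shapes $\Gamma_j\subseteq\Gamma$, such that the levels $B_j\gamma$, $\gamma\in\Gamma_j$, are mutually disjoint. Its remainder is the complement of the union of the levels. A shape is $(K,\eps)$-invariant if $\abs{\Gamma_jK\triangle\Gamma_j}<\eps\abs{\Gamma_j}$.

\begin{defn}[\cite{Niu-Z}]
The system has the (URP) if, for every nonempty finite $K\subseteq\Gamma$ and every $\eps>0$, there is a castle with closed bases and $(K,\eps)$-invariant shapes whose remainder $R$ satisfies $\ocap(R)<\eps$.

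It has the (COS) if there are $\lambda\in(0,1]$ and $m\in\mathbb N$ such that, whenever $f,g\in D$ are positive and $\mathrm d_\tau(f)<\lambda\,\mathrm d_\tau(g)$ for all $\tau\in\tr(A)$, the element $f$ is Cuntz subequivalent in $A$ to the direct sum of $m$ copies of $g$.
\end{defn}

\begin{thm}[Theorem 3.13 of \cite{KS}]\label{KS-castle}
If $X$ is zero-dimensional, then for every $K$ and $\eps$ there is a castle with clopen bases and $(K,\eps)$-invariant shapes whose remainder $R$ satisfies $\ocap(R)<\eps$.
\end{thm}

The system has the marker property if, for every finite $F\subseteq\Gamma\setminus\{e\}$, there is an open set $U$ with $U\Gamma=X$ and $U\cap U\gamma=\varnothing$ for all $\gamma\in F$. A free and minimal system has this property, since any small enough nonempty open set will do.

\begin{thm}\label{known}
Let $(X,\Gamma)$ be free and minimal, with the (URP).
\begin{enumerate}
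\item If $\mdim(X,\Gamma)=0$, then the (SBP) holds (Niu; see Section 2.4 of \cite{EN-C}).
\item $\rc(A)\geq\frac12\mdim(X,\Gamma)$, with equality if the (COS) holds (Theorem 1.2 of \cite{EN-rc}).
\item If the (COS) holds, then $A$ has stable rank one \cite{LN}. If the (SBP) holds as well, then $A\cong A\otimes\mathcal Z$ \cite{Niu-abs}.
\end{enumerate}
\end{thm}

\subsection{Alternating full groups}\label{sec-full}

Let a group $G$ act minimally on a Cantor set $\Sigma$. The topological full group consists of the homeomorphisms of $\Sigma$ which agree locally with elements of $G$. A $3$-cycle is an element $\sigma$ of this group with $\sigma^3=1$ whose support is a disjoint union $V\sqcup V\sigma\sqcup V\sigma^2$, with $V$ clopen. For a nonempty clopen set $Q$, let $\Alt(Q)$ be the group generated by the $3$-cycles supported in $Q$.

The alternating full group is $\Alt(\Sigma)$; it is normal in the topological full group. Each $\Alt(Q)$ is infinite, and it is simple by Theorem 1.1 of \cite{Nek}, applied to the groupoid of germs restricted to $Q$. In particular, $\Alt(Q)$ has no proper subgroup of finite index.

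\section{Property (C)}

\begin{lem}\label{almost-proj}
Let $0<\eps<1/4$, and let $u\in A$ be a contraction satisfying conditions (2) and (3) of Definition \ref{defn-C}. Then $b=\abs{\mathbb E(u)}^2$ satisfies
$$\int b(1-b)\,d\mu\leq3\eps,\quad \mu\in\mathcal M.$$
\end{lem}

\begin{proof}
Put $b_\gamma=\abs{\mathbb E(uu_\gamma^*)}^2$, so that $b_e=b$. Then
\begin{equation}\label{fourier}
\mathbb E(udu^*)(x)=\sum_{\gamma}b_\gamma(x)d(x\gamma),\quad d\in D,
\end{equation}
and in particular $\sum_\gamma b_\gamma=\mathbb E(uu^*)\leq1$.

Fix $\mu\in\mathcal M$, let $\tau=\mu\circ\mathbb E$, and let $d\in(D)_1$. Since $\mathbb E$ is the orthogonal projection onto $D$ for $\norm\cdot_{2,\tau}$, conditions (2) and (3) give
$$\norm{\mathbb E(udu^*)}_{2,\tau}\geq\norm{udu^*}_{2,\tau}-\eps\geq\norm{u^*udu^*u}_{2,\tau}-\eps\geq\norm d_{2,\tau}-3\eps.$$
Any Borel function $d:X\to\{1,-1\}$ is a $\mu$-almost everywhere limit of elements of $(D)_1$. By \eqref{fourier}, invariance of $\mu$, and dominated convergence, it therefore satisfies
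$$\int\Big(\sum_\gamma b_\gamma(x)d(x\gamma)\Big)^2d\mu(x)\geq(1-3\eps)^2\geq1-6\eps.$$

Let $\mathcal P$ be a finite Borel partition of $X$, and average this inequality over all choices of a sign on each cell of $\mathcal P$. The result is
$$\int\sum_{(\gamma,\gamma')}b_\gamma(x)b_{\gamma'}(x)\,d\mu(x)\geq1-6\eps,$$
where the sum is over the pairs for which $x\gamma$ and $x\gamma'$ lie in the same cell. Let the mesh of $\mathcal P$ tend to $0$. By freeness and dominated convergence, $\int\sum_\gamma b_\gamma^2\,d\mu\geq1-6\eps$. Since
$$\sum_\gamma b_\gamma^2\leq b^2+(1-b)^2=1-2b(1-b),$$
the lemma follows.
\end{proof}

\begin{lem}\label{interpolate}
Assume that $(X,\Gamma)$ is minimal and that $(D,A)$ has Property (C). Let $K\subseteq V\subseteq X$, with $K$ closed and $V$ open, and let $\eta>0$. Then there is a continuous function $p:X\to[0,1]$ such that, for all $\mu\in\mathcal M$,
\begin{equation}\label{three-est}
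\int p(1-p)\,d\mu\leq\eta,\qquad\int_K(1-p)\,d\mu\leq\eta,\qquad\int_{X\setminus V}p\,d\mu\leq\eta.
\end{equation}
\end{lem}

\begin{proof}
Suppose that $K\subseteq K_1\cup\dots\cup K_J$, and that $p_j$ satisfies \eqref{three-est} for $K_j$, $V$, and $\eta/J$. Then $\max_jp_j$ satisfies \eqref{three-est} for $K$, $V$, and $\eta$. By compactness, it is therefore enough to find, for each $x\in V$, a closed neighbourhood $K_x\subseteq V$ of $x$ for which the statement holds for all $\eta$.

The space $X$ has no isolated points, so the orbit of $x$ meets $V$ infinitely often. Hence there are $\gamma_1,\gamma_2\in\Gamma$ and an open set $O\ni x$ such that $O$, $O\gamma_1$, $O\gamma_2$ are disjoint subsets of $V$. Choose a closed neighbourhood $K_x\subseteq O$ of $x$, and positive contractions $f,g,h\in D$ with
$$f|_{K_x}=1,\qquad\{f>0\}\subseteq O,\qquad\{g>0\}=O\gamma_1\cup O\gamma_2,\qquad\{h>0\}=V.$$
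Then $f,g\in\overline{hDh}$ and $fg=0$. By minimality $\mu(O)>0$, so $\mathrm d_\tau(f)\leq\mu(O)<2\mu(O)=\mathrm d_\tau(g)$ for every $\tau=\mu\circ\mathbb E$.

Let $0<\eps<\min\{1/4,\eta/3\}$, and let $u$ be given by Property (C). Put $b=\abs{\mathbb E(u)}^2$ and $p=1-b$. The first estimate in \eqref{three-est} is Lemma \ref{almost-proj}.

Since $f$ annihilates $\overline{gAg}$, one has $\norm{fufu^*}_{2,\tau}<\eps$, and hence $\norm{fuf}_{2,\tau}<2\eps$. As $\mathbb E(fuf)=f^2\mathbb E(u)$, it follows that $\int_{K_x}b\,d\mu\leq4\eps^2\leq\eta$.

Finally, since $u\in\overline{hAh}+\Comp1$, the functions $\mathbb E(uu_\gamma^*)$ with $\gamma\neq e$ vanish outside $V$. So $b=\mathbb E(uu^*)$ outside $V$, and $\int_{X\setminus V}p\,d\mu\leq\tau(1-uu^*)<\eps$.
\end{proof}

\begin{thm}\label{thm-C}
Let $(X,\Gamma)$ be free and minimal. Then $(D,A)$ has Property (C) if, and only if, $(X,\Gamma)$ has the (SBP).
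\end{thm}

\begin{proof}
That the (SBP) implies Property (C), for every free and minimal action of a countable amenable group, is Theorem 3.3 of \cite{EN-C}.

Assume Property (C), and let $\varphi\in D$ be real and $\eps>0$. Apply Lemma \ref{interpolate} with $K=\{\varphi\geq0\}$, $V=\{\varphi>-\eps\}$, and $\eta=\eps/12$. Put
$$\psi=\varphi+2\eps(2p-1),$$
so that $\norm{\psi-\varphi}\leq2\eps$. Consider the set
$$N=\{\tfrac18\leq p\leq\tfrac78\}\cup\big(K\cap\{p<\tfrac18\}\big)\cup\big(\{p>\tfrac78\}\setminus V\big).$$
By \eqref{three-est}, $\capa(N)\leq(\frac{64}7+\frac87+\frac87)\eta<\eps$. If $x\notin N$, there are two cases. Either $p(x)>\frac78$ and $x\in V$, in which case $\psi(x)>\eps/2$; or $p(x)<\frac18$ and $x\notin K$, in which case $\psi(x)<-\eps$. So $\chi_{\eps/4}(\psi)$ vanishes outside $N$. Since $\eps$ is arbitrary, Theorem \ref{SBP-criterion} gives the (SBP).
\end{proof}

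\section{Some lemmas on functions with small support}

By a \emph{code} we mean a continuous map $f=(f_1,\dots,f_r):X\to[0,1]^r$, where $r$ is arbitrary. Its \emph{weight} is
$$w(f)=\sup_{\mu\in\mathcal M}\sum_{i=1}^r\mu(\{f_i>0\}).$$
Write $x\sim_fy$ if $f(x\gamma)=f(y\gamma)$ for all $\gamma\in\Gamma$. This is a closed, invariant equivalence relation. So
$$H_f(x)=\{\gamma\in\Gamma:x\gamma\sim_fx\}$$
is a subgroup, $H_f(xg)=g^{-1}H_f(x)g$, and $x\lambda\sim_fx\lambda'$ exactly when $\lambda'\lambda^{-1}\in H_f(x)$. The concatenation of two codes satisfies
$$w(f,f')\leq w(f)+w(f')\quad\text{and}\quad H_{(f,f')}(x)=H_f(x)\cap H_{f'}(x).$$

\begin{defn}
An element $s\in\Gamma\setminus\{e\}$ is \emph{visible} if for every $\eps>0$ there is a code $f$ with $w(f)<\eps$ such that $s\notin H_f(x)$ for all $x\in X$. A subgroup is visible if all its elements other than $e$ are.

A subset $S\subseteq\Gamma$ is \emph{sweeping} if for every $\eps>0$ there is an open set $U$ with $\capa(U)<\eps$ and $US=X$.
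\end{defn}

In the next lemma, it is important that $r$ does not depend on $U$.

\begin{lem}\label{local}
For every finite set $F\subseteq\Gamma\setminus\{e\}$ there is a number $r=r(F)$ with the following property. For every open set $U$ there is a code $f$ with $w(f)\leq r\capa(U)$ such that $H_f(x)\cap F=\varnothing$ for all $x\in U$.
\end{lem}

\begin{proof}
By freeness and compactness, there is an open cover $O_1,\dots,O_r$ of $X$ with $O_i\cap O_i\gamma=\varnothing$ for all $\gamma\in F$. Choose $f_i$ with $\{f_i>0\}=O_i\cap U$. If $x\in O_i\cap U$ and $\gamma\in F$, then $f_i(x)>0=f_i(x\gamma)$.
\end{proof}

\begin{cor}\label{mostly}
Let $s\neq e$. Suppose that for every $\eps>0$ there is a code $f$ with $w(f)<\eps$ such that the closed set $Z=\{x:s\in H_f(x)\}$ has $\capa(Z)<\eps$. Then $s$ is visible.
\end{cor}

\begin{proof}
Choose an open set $U\supseteq Z$ with $\capa(U)<\eps$, and concatenate $f$ with the code which Lemma \ref{local} gives for $\{s\}$ and $U$. The weight is less than $(1+r(\{s\}))\eps$.
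\end{proof}

Any finite number of translates of a code can be discretized at once, with an error which does not grow with that number.

\begin{lem}\label{sampling}
Let $f$ be a code, and let $\mathcal K\subseteq X\times X$ be a compact set such that $x\not\sim_fy$ for all $(x,y)\in\mathcal K$. Then there are a closed set $B$ with $\capa(B)\leq w(f)$, and a continuous map $c$ from $X\setminus B$ to a finite set, such that $c(x)\neq c(y)$ whenever $(x,y)\in\mathcal K$ and $x,y\notin B$.
\end{lem}

\begin{proof}
By compactness there are a finite set $E\subseteq\Gamma$ and $\eta>0$ such that
\begin{equation}\label{gap}
\max_{i,\ \gamma\in E}\abs{f_i(x\gamma)-f_i(y\gamma)}\geq\eta,\quad(x,y)\in\mathcal K.
\end{equation}
Choose \emph{mutually disjoint} finite sets $T_\gamma\subseteq(0,1)$, $\gamma\in E$, such that every component of $[0,1]\setminus T_\gamma$ has length less than $\eta$. Let $B$ be the set of $x$ such that $f_i(x\gamma)\in T_\gamma$ for some $i$ and some $\gamma\in E$. For $\mu\in\mathcal M$, invariance and disjointness give
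$$\mu(B)\leq\sum_i\sum_{\gamma\in E}\mu(f_i^{-1}(T_\gamma))\leq\sum_i\mu(\{f_i>0\})\leq w(f).$$
For $x\notin B$, let $c(x)$ record, for each $i$ and $\gamma\in E$, the component of $[0,1]\setminus T_\gamma$ containing $f_i(x\gamma)$. This map is locally constant, and it has the required property by \eqref{gap}.
\end{proof}

The next lemma produces cross sections. The error set of Lemma \ref{sampling} serves as a cross section for the orbits which come near it, and on the other orbits one can argue as in dimension zero.

\begin{lem}\label{section}
Let $\Lambda_1,\dots,\Lambda_k$ be subgroups of $\Gamma$. Suppose that for all $n\in\mathbb N$ and $\eps>0$ there is a code $f$ with $w(f)<\eps$ such that
$$\max_i\,[\Lambda_i:\Lambda_i\cap H_f(x)]\geq n,\quad x\in X.$$
Then $\Lambda_1\cup\dots\cup\Lambda_k$ is sweeping.
\end{lem}

\begin{proof}
Fix $n$, $\eps$, and $f$. For each $x$ there is an $n$-element subset $L$ of some $\Lambda_i$ such that the points $x\lambda$, $\lambda\in L$, are mutually inequivalent under $\sim_f$. This remains true on a neighbourhood of $x$. So $X$ is covered by finitely many closed sets $P_j$, each with an $n$-element set $L_j\subseteq\Lambda_{i(j)}$ which works for all $x\in P_j$. Apply Lemma \ref{sampling} to the set of pairs
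$$(x\lambda,x\lambda'),\quad x\in P_j,\ \ \lambda,\lambda'\in L_j,\ \ \lambda\neq\lambda',$$
to obtain $B$ and $c$. Choose an open set $U_0\supseteq B$ with $\capa(U_0)<\eps$.

Fix $i$, and put
$$Y=X\setminus U_0\Lambda_i,\qquad L=\bigcup_{i(j)=i}L_j\subseteq\Lambda_i.$$
The set $Y$ is compact, $\Lambda_i$-invariant, and disjoint from $B$. Hence $x\mapsto(c(x\lambda))_{\lambda\in L}$ is a locally constant map on $Y$. Let $Q_1,\dots,Q_m$ be those of its level sets on which the tuple has at least $n$ distinct entries. They are clopen in $Y$, and they cover $P_j\cap Y$ whenever $i(j)=i$. For each $l$ there is an $n$-element set $L'_l\subseteq L$ such that the sets $Q_l\lambda$, $\lambda\in L'_l$, are mutually disjoint, because $c$ takes different constant values on them.

Define recursively
$$C_l=Q_l\setminus(C_1\cup\dots\cup C_{l-1})LL^{-1},\qquad C=C_1\cup\dots\cup C_m.$$
These sets are clopen in $Y$, and so closed in $X$, and $Q_1\cup\dots\cup Q_m\subseteq C\Lambda_i$. The sets $C_l\lambda$, for $1\leq l\leq m$ and $\lambda\in L'_l$, are mutually disjoint: for equal $l$ by the choice of $L_l'$, and for different $l$ by the definition of $C_l$. Therefore $\capa(C)\leq1/n$. Choose an open set $U_i\supseteq C$ with $\capa(U_i)<2/n$. Then $P_j\subseteq(U_0\cup U_i)\Lambda_i$ whenever $i(j)=i$.

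Thus $U=U_0\cup U_1\cup\dots\cup U_k$ satisfies $U(\Lambda_1\cup\dots\cup\Lambda_k)=X$ and $\capa(U)<\eps+2k/n$.
\end{proof}

\begin{cor}\label{vis-sweep}
Every infinite visible subgroup is sweeping.
\end{cor}

\begin{proof}
Let $L$ be an $n$-element subset of the subgroup. Concatenation gives codes $f$ of arbitrarily small weight with $H_f(x)\cap LL^{-1}=\{e\}$ for all $x$. Apply Lemma \ref{section}.
\end{proof}

\section{A criterion for the uniform Rokhlin property}

Lemma \ref{sampling} gives no bound on the number of values of $c$ as the error tends to zero. To build towers, such a bound is needed.

\begin{lem}\label{three}
Assume that $\Gamma$ is visible. For every $s\neq e$ and $\delta>0$, there are an open set $G$ with $\capa(X\setminus G)<\delta$ and a continuous map $c:G\to\{1,2,3\}$ such that $c(x)\neq c(xs)$ whenever $x,xs\in G$.
\end{lem}

\begin{proof}
Suppose first that $s$ has finite order $m$. Choose a code $f$ with $w(f)<\delta/m$ and $x\not\sim_fxs$ for all $x$. Lemma \ref{sampling}, applied to the pairs $(x,xs)$, gives a closed set $B$ and a map $c_0:X\setminus B\to\{1,\dots,q\}$. Put $G=X\setminus B\langle s\rangle$. This set is open and $s$-invariant, and $\capa(X\setminus G)<\delta$. For $j=1,\dots,q$ in turn, give each $x\in G$ with $c_0(x)=j$ the least value $c(x)\in\{1,2,3\}$ not already given to $xs$ or $xs^{-1}$. Then $c(x)\neq c(xs)$. Also, $c(x)$ depends only on $c_0(x),\dots,c_0(xs^{m-1})$, so $c$ is continuous.

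Now suppose that $s$ has infinite order. Choose $\ell\in\mathbb N$ with $3/\ell<\delta/2$. By Corollary \ref{vis-sweep}, there is an open set $U$ with $U\langle s\rangle=X$ and $(\ell+1)\capa(U)<\delta/2$. By compactness there are $M\in\mathbb N$ and a closed set $K\subseteq U$ with $\bigcup_{\abs j\leq M}Ks^j=X$. So for each $x$, one of $x,xs,\dots,xs^{2M}$ lies in $K$. Choose a continuous function $\rho:X\to[0,1]$ which is $1$ on $K$ and has closed support $L\subseteq U$, and put
$$h(x)=\sum_{j\geq0}\ \prod_{i=0}^j(1-\rho(xs^i)).$$
The terms with $j\geq2M$ vanish, so $h$ is continuous. Moreover $h(x)=(1-\rho(x))(1+h(xs))$.

Fix an irrational number $\alpha\in(\frac13,\frac23)$, and let $\theta:X\to\Real/\Int$ be $\alpha h$ modulo $1$. Then
$$\theta(xs)=\theta(x)-\alpha,\quad x\notin L.$$
Let $Z=\theta^{-1}(\{0,\frac13,\frac23\})$ and $G=X\setminus(L\cup Z)$. For $x\in G$, let $c(x)$ tell which of the three complementary open arcs contains $\theta(x)$. Rotation by $\alpha$ moves each of these arcs off itself, so $c(x)\neq c(xs)$ whenever $x,xs\in G$.

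If none of $x,xs,\dots,xs^{\ell-1}$ is in $L$, then $\theta$ is injective on these points, and at most three of them are in $Z$. Integrating, one obtains $\ell\mu(Z)\leq3+\ell^2\mu(L)$ for all $\mu\in\mathcal M$. Hence $\capa(X\setminus G)\leq3/\ell+(\ell+1)\capa(U)<\delta$.
\end{proof}

\begin{thm}\label{criterion}
A free dynamical system $(X,\Gamma)$ has the (URP) if, and only if, $\Gamma$ is visible.
\end{thm}

\begin{proof}
Assume that $\Gamma$ is visible, and let $K$ and $\eps$ be given. Let $\Omega$ be the space of maps $\omega:\Gamma\times(\Gamma\setminus\{e\})\to\{1,2,3\}$ such that
$$\omega(\gamma,s)\neq\omega(\gamma s,s)\quad\text{for all }\gamma,s,$$
with the action $(\omega g)(\gamma,s)=\omega(g\gamma,s)$. It is nonempty, compact, metrizable, and zero-dimensional. The action is free, since $(\omega g)(e,g)\neq\omega(e,g)$ for $g\neq e$. By Theorem \ref{KS-castle}, $\Omega$ has a castle $(\Omega_j,\Gamma_j)$ with clopen bases and $(K,\eps)$-invariant shapes, whose remainder $R_\Omega$ has $\ocap(R_\Omega)<\eps/2$. Membership in the sets $\Omega_j$ depends only on the coordinates in some finite set $E\times S$. Put $T=\bigcup_j\Gamma_j$, and choose $\delta>0$ with $\abs T\abs E\abs S\delta<\eps/2$.

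For $s\in S$, take $c_s:G_s\to\{1,2,3\}$ from Lemma \ref{three}, with $\capa(X\setminus G_s)<\delta$. For the other $s\neq e$, let $G_s=\varnothing$. The graph on $X$ with edges $\{x,xs\}$ has degree at most $2$. So each $c_s$ extends, one orbit at a time, to a map $c_s:X\to\{1,2,3\}$ with $c_s(x)\neq c_s(xs)$ for all $x$. (The extension need not be measurable.) The formula $\Phi(x)(\gamma,s)=c_s(x\gamma)$ defines an equivariant map $\Phi:X\to\Omega$. Its coordinates in $E\times S$ are continuous on the open set
$$G=\{x:x\gamma\in G_s\text{ for all }(\gamma,s)\in E\times S\}.$$
Hence the sets $O_j=G\cap\Phi^{-1}(\Omega_j)$ are open, and $(O_j,\Gamma_j)$ is a castle in $X$ by equivariance. Let $R$ be its remainder, a closed set.

If $x\in R$ and $\Phi(x)\in\Omega_j\gamma$ with $\gamma\in\Gamma_j$, then $x\gamma^{-1}\notin G$. Therefore the Borel set $R'=R\setminus(X\setminus G)T$ is contained in $\Phi^{-1}(R_\Omega)$. By equivariance, $\capa(R')\leq\ocap(R')\leq\ocap(R_\Omega)$. Thus
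$$\capa(R)<\eps/2+\abs T\abs E\abs S\delta<\eps.$$
Choose an open set $U\supseteq R$ with $\capa(\overline U)<\eps$. The levels $O_j\gamma$ are disjoint open sets covering $X\setminus U$, so each $O_j\gamma\setminus U$ is closed. Then
$$B_j=\bigcup_{\gamma\in\Gamma_j}(O_j\gamma\setminus U)\gamma^{-1}\subseteq O_j$$
is closed, and the remainder of $(B_j,\Gamma_j)$ is contained in $\overline U$. Since $\ocap(\overline U)=\capa(\overline U)<\eps$, this proves the (URP).

Conversely, assume the (URP), and let $s\neq e$ and $0<\eps<1$. Take $K\supseteq\{e,s\}$ with $\abs K>2/\eps$, and a castle $(B_j,\Gamma_j)$ as in the definition of the (URP). Then $\abs{\Gamma_j}>1/\eps$. Enlarge the bases to open sets $O_j$ which still form a castle, and choose $f_j$ with $\{f_j>0\}=O_j$. The code $f=(f_j)$ has $w(f)<\eps$. Let $x\in O_j\gamma$, where $\gamma,\gamma s\in\Gamma_j$. Then $xs\notin O_j\gamma$, so $f_j(x\gamma^{-1})>0=f_j(xs\gamma^{-1})$, and $s\notin H_f(x)$. The complement of these levels has capacity at most $2\eps$. By Corollary \ref{mostly}, $s$ is visible.
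\end{proof}

\section{Commuting subgroups}

\begin{prop}\label{rules}
Let $S\subseteq\Gamma$ be sweeping.
\begin{enumerate}
\item If $s\neq e$ commutes with every element of $S$, then $s$ is visible.
\item If $\Lambda_1,\dots,\Lambda_k$ are infinite subgroups, and each element of $S$ normalizes at least one of them, then $\bigcup_i\Lambda_i$ is sweeping.
\item If $S$ is a nontrivial subgroup generated by subgroups $\Lambda_1,\dots,\Lambda_k$, none of which has a proper subgroup of finite index, then $\bigcup_i\Lambda_i$ is sweeping.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F\subseteq\Gamma\setminus\{e\}$ be finite, and let $\eps>0$. Apply Lemma \ref{local} to an open set $U$ with $US=X$ and $r(F)\capa(U)<\eps$. One obtains a code $f$ with $w(f)<\eps$ such that
\begin{equation}\label{conj}
\text{for every }x\in X\text{ there is }g\in S\text{ with }H_f(x)\cap g^{-1}Fg=\varnothing.
\end{equation}
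Indeed, write $x=yg$ with $y\in U$ and $g\in S$, and recall that $H_f(x)=g^{-1}H_f(y)g$.

For (1), take $F=\{s\}$.

For (2), choose $n$-element sets $L_i\subseteq\Lambda_i$, and take $F=\bigcup_iL_iL_i^{-1}\setminus\{e\}$. If $g$ in \eqref{conj} normalizes $\Lambda_i$, then the $n$ elements of $g^{-1}L_ig\subseteq\Lambda_i$ lie in distinct right cosets of $H_f(x)$. So Lemma \ref{section} applies.

For (3), take $F=\{t\}$ with $e\neq t\in S$. By \eqref{conj}, $H_f(x)$ does not contain $S$, so it fails to contain some $\Lambda_i$. Then $[\Lambda_i:\Lambda_i\cap H_f(x)]=\infty$, and Lemma \ref{section} applies.
\end{proof}

\begin{prop}\label{climb}
Let $N$ be a visible subgroup, and let $s\neq e$. If $N\cap sNs^{-1}$ is infinite, then $s$ is visible.
\end{prop}

\begin{proof}
Put $N_0=N\cap sNs^{-1}$, and let $C$ be the subgroup of elements of $N_0$ which commute with $s$. If $C$ is infinite, it is sweeping by Corollary \ref{vis-sweep}, and $s$ is visible by Proposition \ref{rules}(1).

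Suppose that $C$ is finite. For any $n$, there are $a_1,\dots,a_n\in N_0$ such that the elements $t_i=a_isa_i^{-1}$ are distinct. For $i\neq j$,
$$t_i^{-1}t_j=a_i\cdot s^{-1}(a_i^{-1}a_j)s\cdot a_j^{-1}\in N\setminus\{e\}.$$
Since $N$ is visible, there is a code $f$ of arbitrarily small weight such that no $H_f(x)$ contains any of these elements. So each $H_f(x)$ contains at most one $t_i$. With $Z=\{x:s\in H_f(x)\}$, one has $Za_i^{-1}=\{x:t_i\in H_f(x)\}$. These $n$ translates of $Z$ are disjoint, and hence $\capa(Z)\leq1/n$. By Corollary \ref{mostly}, $s$ is visible.
\end{proof}

\begin{cor}\label{subnormal}
Let $N$ be an infinite subnormal subgroup of $\Gamma$.
\begin{enumerate}
\item If $(X,\Gamma)$ has the marker property, then $N$ is sweeping.
\item If $N$ is visible, then $\Gamma$ is visible.
\end{enumerate}
\end{cor}

\begin{proof}
If $L\subseteq\Gamma$ has $n$ elements, a marker $U$ for $LL^{-1}\setminus\{e\}$ has $n$ disjoint translates, so $\capa(U)\leq1/n$. Thus the marker property makes $\Gamma$ sweeping. For (1), descend a subnormal series from $\Gamma$ to $N$, using Proposition \ref{rules}(2). For (2), ascend it, using Proposition \ref{climb}.
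\end{proof}

\begin{thm}\label{thm-G}
Let $\Gamma\in\mathcal G$, and let $(X,\Gamma)$ be a free dynamical system with the marker property, for instance a free and minimal one. Then $(X,\Gamma)$ has the (URP).
\end{thm}

\begin{proof}
By Theorem \ref{criterion} and Corollary \ref{subnormal}(2), it is enough to find an infinite subnormal subgroup which is visible.

In case (a) of Definition \ref{defn-G}, let $N_1$ and $N_2$ be the commuting subgroups. Then $N_1$ is sweeping by Corollary \ref{subnormal}(1), and so $N_2$ is visible by Proposition \ref{rules}(1).

In case (b), let $N=\Alt(\Sigma)$ be subnormal. It is sweeping by Corollary \ref{subnormal}(1). We first show that $\Alt(Q)$ is visible for every nonempty proper clopen set $Q\subseteq\Sigma$. Choose disjoint nonempty clopen sets $P_1,\dots,P_4\subseteq\Sigma\setminus Q$. By subdividing its support, any $3$-cycle can be written as a product of $3$-cycles, each of whose three pieces meets at most one $P_i$. The support of each such factor misses some $P_i$. So the four groups $\Alt(\Sigma\setminus P_i)$ generate $N$, and their union is sweeping by Proposition \ref{rules}(3).

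The group $\Alt(\Sigma\setminus P_i)$ commutes with the infinite group $\Alt(P_i)$. Hence $\bigcup_i\Alt(P_i)$ is sweeping by Proposition \ref{rules}(2). This set commutes with $\Alt(Q)$, which is therefore visible by Proposition \ref{rules}(1).

Now let $e\neq s\in N$. Pick $\xi\in\Sigma$ and a proper clopen set $Q$ containing $\xi$ and $\xi s$. Then $\Alt(Q)\cap s\Alt(Q)s^{-1}$ contains the infinite group $\Alt(Q\cap Qs^{-1})$. By Proposition \ref{climb}, $s$ is visible. So $N$ is visible.
\end{proof}

\begin{example}\label{examples}
Each of the following groups is in $\mathcal G$, provided that it is countable and amenable. So is every countable amenable group having one of them as a subnormal subgroup.
\begin{enumerate}
\item \emph{Infinite virtually solvable groups.} Take a normal solvable subgroup of finite index, and let $N$ be the last infinite term of its derived series. The centralizer $C$ of the finite group $[N,N]$ in $N$ is normal, of finite index, and nilpotent. A maximal abelian normal subgroup $N_1$ of $C$ is its own centralizer in $C$, and is therefore infinite. Take $N_2=N_1$.
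\item \emph{Direct products of two infinite groups.}
\item \emph{Restricted wreath products $G\wr\Lambda$, with $G$ nontrivial and $\Lambda$ infinite.} The base is normal, and is a direct product of two infinite groups.
\item \emph{Weakly branch groups}, such as the Grigorchuk group. The rigid stabilizers of two vertices on the same level are infinite, commute, and are normal in the stabilizer of that level.
\item \emph{Topological full groups of minimal Cantor systems, and their alternating subgroups.} These are amenable for $\Int$-systems \cite{JM}, so $\mathcal G$ contains finitely generated simple groups.
\end{enumerate}
\end{example}

\section{The small boundary property and $\mathcal Z$-absorption}\label{sec-final}

\begin{cor}\label{cor-G}
Let $(X,\Gamma)$ be free and minimal, with $\Gamma\in\mathcal G$.
\begin{enumerate}
\item Property (C) for $(D,A)$, the (SBP), and $\mdim(X,\Gamma)=0$ are equivalent.
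\item $\rc(A)\geq\frac12\mdim(X,\Gamma)$.
\item $A\cong A\otimes\mathcal Z$ if, and only if, $(X,\Gamma)$ has the (SBP) and the (COS). In particular, $\mathcal Z$-absorption implies the (SBP) and Property (C).
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{thm-G}, the system has the (URP), so Theorem \ref{known} applies. Statement (1) follows from Theorem \ref{thm-C}, Theorem \ref{known}(1), and the fact that the (SBP) implies zero mean dimension. Statement (2) is Theorem \ref{known}(2).

If $A$ is $\mathcal Z$-absorbing, it has strict comparison \cite{Rordam}. This gives the (COS), with $\lambda=m=1$. It also gives $\rc(A)=0$, and hence the (SBP) by (2) and (1). The converse is Theorem \ref{known}(3).
\end{proof}

\begin{cor}\label{cor-nil}
Let $(X,\Gamma)$ be free and minimal, where $\Gamma$ is an infinite, finitely generated, virtually nilpotent group. Then $A$ has stable rank one,
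$$\rc(A)=\tfrac12\mdim(X,\Gamma),$$
and $\mathcal Z$-absorption, Property (C), the (SBP), and zero mean dimension are equivalent. Moreover, if $\mdim(X,\Gamma)<M/2$ with $M\in\mathbb N$, then $X$ embeds equivariantly in $([0,1]^M)^\Gamma$.
\end{cor}

\begin{proof}
The group is in $\mathcal G$ and has polynomial growth. By Theorem A of \cite{Nar-poly}, every minimal action of such a group on a compact metrizable space has dynamical comparison, which implies the (COS) (see Section 12 of \cite{Kerr}). The statements on $A$ now follow from Theorem \ref{thm-G}, Theorem \ref{known}, and Corollary \ref{cor-G}. The last statement is the embedding theorem of \cite{Nar-URP}, which holds for free actions with the (URP) and dynamical comparison.
\end{proof}

\begin{rem}\label{rem-open}
Two questions are not settled here. The first is whether Theorem \ref{thm-G} holds for all amenable groups. By Theorem \ref{criterion}, this asks whether every $s\neq e$ is visible in every free and minimal action. Our argument relies on commuting subgroups, and does not cover all locally finite groups.

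The second is whether the (COS) can be dropped from Corollary \ref{cor-G}(3). Glasner and Liu \cite{GlL} have proved comparison for all amenable groups, but for zero-dimensional spaces and for free actions with the topological small boundary property, which is a stronger assumption than the (SBP).
\end{rem}

\begin{thebibliography}{99}

\bibitem{EN-I} G.~A. Elliott and Z.~Niu, \emph{On the small boundary property, $\mathcal Z$-absorption, and Bauer simplexes}, preprint, 2024.

\bibitem{EN-C} G.~A. Elliott and Z.~Niu, \emph{On the small boundary property and $\mathcal Z$-absorption}, arXiv:2504.03611.

\bibitem{EN-rc} G.~A. Elliott and Z.~Niu, \emph{Mean dimension and radius of comparison}, arXiv:2610.11143.

\bibitem{EN-Cartan} G.~A. Elliott and Z.~Niu, \emph{Classification of uniform tracial Cartan pairs for amenable group actions}, arXiv:2611.40355.

\bibitem{Gab} D.~Gaboriau, \emph{Co\^ut des relations d'\'equivalence et des groupes}, Invent. Math. 139 (2000), 41--98.

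\bibitem{GlL} E.~Glasner and C.~Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

\bibitem{GuL} Y.~Gutman and C.~Liu, \emph{Generic sharp shift embedding for amenable group actions with the uniform Rokhlin property and comparison}, arXiv:2609.31735.

\bibitem{JM} K.~Juschenko and N.~Monod, \emph{Cantor systems, piecewise translations and simple amenable groups}, Ann. of Math. 178 (2013), 775--787.

\bibitem{Kerr} D.~Kerr, \emph{Dimension, comparison, and almost finiteness}, J. Eur. Math. Soc. 22 (2020), 3697--3745.

\bibitem{KS} D.~Kerr and G.~Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. 374 (2020), 1--31.

\bibitem{LN} C.~G. Li and Z.~Niu, \emph{Stable rank of $\mathrm C(X)\rtimes\Gamma$}, arXiv:2008.03361.

\bibitem{Lind} E.~Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. IH\'ES 89 (1999), 227--262.

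\bibitem{LW} E.~Lindenstrauss and B.~Weiss, \emph{Mean topological dimension}, Israel J. Math. 115 (2000), 1--24.

\bibitem{Nar-poly} P.~Naryshkin, \emph{Polynomial growth, comparison, and the small boundary property}, Adv. Math. 406 (2022), 108519.

\bibitem{Nar-ext} P.~Naryshkin, \emph{Group extensions preserve almost finiteness}, J. Funct. Anal. 286 (2024), 110348.

\bibitem{Nar-URP} P.~Naryshkin, \emph{URP, comparison, mean dimension, and sharp shift embeddability}, arXiv:2410.01757.

\bibitem{Nek} V.~Nekrashevych, \emph{Simple groups of dynamical origin}, Ergodic Theory Dynam. Systems 39 (2019), 707--732.

\bibitem{Niu-abs} Z.~Niu, \emph{$\mathcal Z$-stability of transformation group C*-algebras}, Trans. Amer. Math. Soc. 374 (2021), 7525--7551.

\bibitem{Niu-Z} Z.~Niu, \emph{Comparison radius and mean topological dimension: Rokhlin property, comparison of open sets, and subhomogeneous C*-algebras}, J. Anal. Math. 146 (2022), 595--672.

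\bibitem{Niu-Zd} Z.~Niu, \emph{Comparison radius and mean topological dimension: $\mathbb Z^d$-actions}, Canad. J. Math. 76 (2024), 1240--1266.

\bibitem{OAI} OpenAI, \emph{Radius of comparison equals half the mean dimension}, preprint, September 25, 2026.

\bibitem{Rordam} M.~R{\o}rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing C*-algebras}, Internat. J. Math. 15 (2004), 1065--1084.

\end{thebibliography}

\end{document}
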